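\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HF}{\widehat{HF}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1}\quad{\sl #2}\par\nopagebreak\smallskip}

\title{Exponential growth of Heegaard Floer homology in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Heegaard Floer homology, finite cover, Thurston norm, hyperbolic 3--manifold}
\subjclass[2020]{57R58, 57K32, 57M10}

\begin{document}

\begin{abstract}
We show that Heegaard Floer homology detects hyperbolic geometry through its growth in finite covers. Every closed irreducible 3--manifold with a hyperbolic piece has a finite cover, above which the rank of $\HF$ is exponential in the covering degree. For aspherical graph manifolds the growth rate is zero. The lower bound comes from the top term of Floer homology along a surface, and it also holds for covers of knot complements.
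\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer homology was defined by Ozsv\'ath and Szab\'o in \cite{OSz0,OSz1}. Much of its topological content lies in its \emph{top term} along a surface, the summand where the adjunction inequality is an equality. Ni \cite{Ni1} used sutured Heegaard diagrams to isolate the top term for a Seifert surface, and showed that it is unchanged when the manifold is cut along the surface and reglued. The top term was then found to detect fibredness (Ghiggini \cite{Gh}, Ni \cite{Ni2}), and it became part of Juh\'asz's sutured Floer homology \cite{J1,J2}.

These results explain when Floer homology is small. It is natural to ask what makes it large, and in particular whether hyperbolic geometry does. There is a precise prediction for finite covers. Bergeron and Venkatesh \cite{BV}, L\^e \cite{Le} and L\"uck \cite{Lu} have conjectured that the order of the torsion in $H_1$ grows exponentially with the degree along suitable cofinal towers of covers of a hyperbolic 3--manifold. (A tower is \emph{cofinal} if its fundamental groups have trivial intersection.) The rank of $\HF$ is at least this order, so it should grow exponentially too.

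Some results in this direction are known. Lidman and Manolescu \cite{LM} proved rank inequalities for regular covers of prime degree between rational homology spheres; see also Bates and Parikh \cite{BP}. Virtual fibering and the theorem of Liu \cite{Liu} give exponential growth along certain towers of \emph{cyclic} covers, which are not cofinal. For fibred knots, Floer homology has been compared with volume by Baldwin, Hanselman and Sivek \cite{BHS}. To our knowledge, no exponential lower bound has been available along a cofinal tower of a general hyperbolic 3--manifold.

In this paper we prove such a bound, and it holds for \emph{every} cover lying above a fixed one. All manifolds are oriented, and the groups $\HF$ and $SFH$ have $\Z/2$ coefficients.

\begin{thm}\label{main}
Suppose $Y$ is a closed irreducible 3--manifold which is hyperbolic, or which has a hyperbolic piece in its JSJ decomposition. Then there are a finite cover $Y_0\to Y$ and constants $c,C>0$, such that
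$$e^{cn}\le\dim\HF(\wt Y)\le e^{Cn}$$
for every $n$ and every connected $n$--fold cover $\wt Y\to Y_0$.
\end{thm}

For hyperbolic $Y$, this says that $\log\dim\HF(\wt Y)$ is comparable to the volume of $\wt Y$ for all finite covers of $Y_0$. The theorem applies, for example, to the cofinal tower whose $k$th group is the intersection of all subgroups of $\pi_1(Y)$ of index at most $k$.

The geometric hypothesis is exactly the right one. Define the growth rate
$$h(Y)=\sup_{Y_0\to Y}\ \inf_{\wt Y\to Y_0}\ \frac{\log\dim\HF(\wt Y)}{\deg(\wt Y\to Y)},$$
where both arrows run over connected finite covers. Like the simplicial volume, $h$ is multiplicative under finite covers.

\begin{thm}\label{detect}
Suppose $Y$ is a closed irreducible 3--manifold with infinite fundamental group. Then $h(Y)$ is finite, and $h(Y)>0$ if and only if the simplicial volume of $Y$ is positive. Equivalently, $h(Y)=0$ if and only if $Y$ is a graph manifold.
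\end{thm}

Here Seifert manifolds and Sol manifolds count as graph manifolds. There is also a version of the lower bound for knots and links. Recall that $\widehat{HFK}(K)$ is the sutured Floer homology of the exterior of $K$ with two meridional sutures.

\begin{thm}\label{knots}
Suppose $(Y,\gamma)$ is an irreducible balanced sutured manifold, $\partial Y$ consists of tori, and the sutures are essential curves. Suppose the JSJ decomposition of $Y$ has a hyperbolic piece; for example, $Y$ may be the exterior of a hyperbolic knot. Then there are a finite cover $Y_0\to Y$ and a constant $c>0$, such that
$$\dim SFH(\wt Y,\wt\gamma)\ge e^{cn}$$
for every connected $n$--fold cover $\wt Y\to Y_0$. Here $\wt\gamma$ is the preimage of $\gamma$.
\end{thm}

The idea of the proof is as follows. In a cofinal tower the first Betti number grows sublinearly, so $\wt Y$ itself has too little homology to be of use. But if $R\subset Y_0$ is a closed surface of genus at least two, then the complement of its preimage $\wt R$ has first Betti number linear in $n$. The top term along $\wt R$ only depends on this complement, and we can compute its rank in the double of the complement. There it is bounded below by the number of vertices of a face of the dual Thurston ball. We choose $R$ so that this face contains a section of a cube of definite size, with dimension linear in $n$. An estimate from convex geometry then shows that the face has exponentially many vertices.

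Doubling was used for related purposes by Agol, Storm and Thurston \cite{AST} and by Cantwell and Conlon \cite{CC}. The principle that a nontrivial sutured manifold has a Floer polytope of full dimension is due to Juh\'asz \cite{J2}. What we need is a quantitative form of this principle which is uniform in covers.

\begin{rem}
We do not prove the conjecture on torsion, and we do not compare $h(Y)$ with $\mathrm{vol}(Y)/6\pi$. Our constant $c$ depends on $Y$. We also say nothing about towers which do not pass through $Y_0$, such as towers of rational homology spheres.
\end{rem}

The paper is organized as follows.

In Section 2 we recall the results from Floer theory that we need, and compare the top term of a manifold with the top term of a double.

In Section 3 we define calibrated surfaces, and prove the estimate for the number of vertices.

In Section 4 we show that every hyperbolic 3--manifold of finite volume has a finite cover containing a calibrated surface.

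Section 5 combines these results to give the lower bounds. Section 6 contains the upper bounds and the case of graph manifolds.

\section{The top term and the double}

Suppose $N$ is a compact 3--manifold, possibly disconnected. Let $x$ be the Thurston norm on $H_2(N,\partial N;\R)$. Its dual unit ball
$$B(N)=\{e\in H_1(N;\R)\mid e\cdot a\le x(a)\text{ for all }a\in H_2(N,\partial N;\R)\}$$
is a polytope \cite{Th}. If a closed irreducible manifold $Z$ is the union of $N_1$ and $N_2$ along incompressible tori, then $x(a)=x(a\cap N_1)+x(a\cap N_2)$; see \cite[Proposition 3.5]{EN}. Dually, $B(Z)$ is the Minkowski sum
\begin{equation}\label{sum}
B(Z)=i_{1*}B(N_1)+i_{2*}B(N_2),
\end{equation}
where $i_1,i_2$ are the inclusions.

For closed surfaces it is convenient to work with monopole Floer homology. Suppose $Z$ is closed, and $F\subset Z$ is a closed oriented surface which meets every component of $Z$, and whose components $F_i$ have genus at least two. As in \cite{KM2}, the top term is
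$$HM(Z|F)=\bigoplus_{\mathfrak s}HM(Z,\mathfrak s;\Q),$$
summed over those $\mathfrak s$ with $\langle c_1(\mathfrak s),[F_i]\rangle=|\chi(F_i)|$ for all $i$. It has finite dimension. When $Z$ is disconnected, it is the tensor product of the top terms of the components. We use three known results.

\smallskip
(HM1)\quad For non-torsion $\mathfrak s$, the integral groups $HM(Z,\mathfrak s)$ and $HF^+(Z,\mathfrak s)$ are isomorphic as $\Z[U]$--modules \cite{KLT}. Their rank is unchanged by conjugating $\mathfrak s$ or by reversing the orientation of $Z$.

\smallskip
(HM2)\quad If $Z$ is closed and irreducible, then each nonzero vertex of $B(Z)$ is Poincar\'e dual to $c_1(\mathfrak s)$ for some $\mathfrak s$ with $HM(Z,\mathfrak s;\Q)\ne0$. This combines Gabai's taut foliations \cite{Ga} with the nonvanishing theorem in \cite[Section 41.4]{KM1}.

\smallskip
(HM3)\quad (Excision, \cite[Theorem 3.1]{KM2}.) Let $F_1,F_2\subset Z$ be disjoint connected surfaces of the same genus, which is at least two. Suppose either that $Z$ is connected and $F_1,F_2$ are independent in homology, or that $Z$ has two components and each contains one $F_i$ as a nonseparating surface. Cut along $F_1\cup F_2$ and reglue crosswise, to get $Z'$. Then a connected cobordism from $Z$ to $Z'$ induces an isomorphism
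$$HM(Z|F_1\cup F_2)\cong HM(Z'|F_1\cup F_2).$$

\smallskip
The cobordism in (HM3) is a product away from $F_1\cup F_2$. So the isomorphism respects the evaluation of $c_1$ on any surface disjoint from $F_1\cup F_2$.

\begin{prop}\label{double}
Suppose $Z$ is closed and connected. Let $R$ and $S$ be disjoint closed oriented surfaces in $Z$ whose components have genus at least two; $S$ may be empty, but $R$ is not. Suppose no component of $R$ separates $Z$. Let $W$ be $Z$ cut along $R$, with $\partial W=R_+\sqcup R_-$, and let $DW$ be its double. Orient $R_\pm$ as copies of $R$, and let $S'\subset DW$ be the mirror copy of $S$. Then
$$\big(\dim HM(Z|R\cup S)\big)^2=\dim HM(DW|R_+\cup R_-\cup S\cup S').$$
Moreover,
$$\dim\HF(Z)\ge\dim HM(Z|R).$$
\end{prop}

\begin{proof}
Let $R_1,\dots,R_k$ be the components of $R$, and let $W_i$ be $Z$ cut along $R_1\cup\dots\cup R_i$. Then $DW_0=Z\sqcup-Z$ and $DW_k=DW$. Give each mirror copy of a surface the orientation of the original. Then $DW_{i+1}$ is obtained from $DW_i$ by cutting along $R_{i+1}$ and its mirror copy, and regluing crosswise. We check that (HM3) applies.

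When $i=0$, this is the case of two components. When $i>0$, let $V$ be the component of $W_i$ containing $R_{i+1}$. If $R_{i+1}$ does not separate $V$, then it and its mirror copy are independent in the homology of the connected manifold $DV$.

Otherwise $R_{i+1}$ cuts $V$ into $V_1$ and $V_2$. Each $V_j$ has a further boundary component, since $R_{i+1}$ does not separate $Z$. So the copy of $R_{i+1}$ in $DV_j$ is nonseparating, and we can apply (HM3) in the reverse direction, from $DV_1\sqcup DV_2$ to $DV$.

At each stage we keep the conditions on $c_1$ coming from all the other surfaces. We get
$$HM(Z|R\cup S)\otimes HM(-Z|R\cup S)\cong HM(DW|R_+\cup R_-\cup S\cup S'),$$
and the two factors on the left have the same dimension by (HM1).

For the last statement we may assume $HM(Z|R)\ne0$. Let $\Phi$ be the first excision isomorphism, defined on $HM(Z|R_1)\otimes HM(-Z|R_1)$. The $U$--action is defined by a point, which can be moved to any end of a connected cobordism. Hence
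$$\Phi\circ(U\otimes1)=U\circ\Phi=\Phi\circ(1\otimes U),$$
and so $U\otimes1=1\otimes U$. Since $U$ is nilpotent, the second factor has an element $b\ne0$ with $Ub=0$. Then $Ua\otimes b=0$ for all $a$, so $U=0$ on $HM(Z|R_1)$. The inequality now follows from (HM1), the exact triangle relating $\HF$ to $HF^+$, and the universal coefficient theorem.
\end{proof}

\section{Calibrated surfaces}

Let $X$ be a compact 3--manifold whose boundary is empty or consists of tori. Let $R\subset\mathrm{int}(X)$ be a nonempty closed oriented incompressible surface whose components have genus at least two. Let $M$ be $X$ cut along $R$, and let $R_\pm\subset\partial M$ be the two copies of $R$, oriented as $R$ is. Let $N$ be the double of $M$ along $R_+\cup R_-$, and let $f\colon N\to M$ be the folding map.

For a 2--form $\eta$ and a tangent plane $P$, write $|\eta(P)|$ for the absolute value of $\eta$ on an orthonormal basis of $P$. Write $K(P)$ for the sectional curvature.

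\begin{defn}\label{calib}
The surface $R$ is \emph{calibrated} if $\mathrm{int}(N)$ has a complete metric of negative curvature whose ends are hyperbolic cusps, and a compactly supported closed 2--form $\omega$, such that:

(C1)\quad $|\omega(P)|\le-K(P)$ for every tangent plane $P$, with strict inequality at all points outside $R_+\cup R_-$.

(C2)\quad $\int_F\omega=2\pi|\chi(F)|$ for every component $F$ of $R_+\cup R_-$.
\end{defn}

Suppose $\wt X\to X$ is a finite cover, possibly disconnected. We write $\wt R,\wt M,\wt N$ for the corresponding objects. Then $\wt N$ covers $N$, so the preimage of a calibrated surface is calibrated.

The next lemma is the straightening argument of Gromov and Thurston, in variable curvature; compare Inoue and Yano \cite{IY}.

\begin{lem}\label{GB}
Give $\mathrm{int}(N)$ a metric as in Definition \ref{calib}. Suppose $\eta$ is a compactly supported closed 2--form with $|\eta(P)|\le-K(P)$ for all $P$. Then the Poincar\'e dual of $\eta/2\pi$ lies in $B(N)$.
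\end{lem}

\begin{proof}
Let $E$ be a union of cusp neighborhoods disjoint from the support of $\eta$. The components of the preimage of $E$ in the universal cover are convex. So straightening singular simplices by geodesic coning gives a chain map of the pair $(\mathrm{int}(N),E)$, which is chain homotopic to the identity.

A nondegenerate straight triangle $\sigma$ is a ruled surface with geodesic sides. Its Gauss curvature $K_\sigma$ is at most the sectional curvature of its tangent plane. By the Gauss--Bonnet formula,
$$\Big|\int_\sigma\eta\Big|\le\int_\sigma-K_\sigma\,dA\le\pi.$$
Hence $\langle\eta,a\rangle\le\pi\|a\|_1$ for $a\in H_2(N,\partial N;\R)$, where $\|\cdot\|_1$ is the Gromov norm. Finally $\|a\|_1\le2x(a)$, as one sees by triangulating finite covers of a surface representing $a$.
\end{proof}

Suppose $R$ is calibrated. Let $\mathcal F(\wt N)$ be the set of all $e\in B(\wt N)$ such that $e\cdot[F]=|\chi(F)|$ for every component $F$ of $\wt R_+\cup\wt R_-$. By Lemma \ref{GB} and (C2), this set is nonempty. It is a face of $B(\wt N)$, since $x([F])\le|\chi(F)|$.

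We will count its vertices with the following lemma. Estimates of this kind go back to Figiel, Lindenstrauss and Milman \cite{FLM}.

\begin{lem}\label{convex}
Let $Q=[-1,1]^m$, let $\mathcal Z\subset\R^m$ be a subspace, and let $p$ be a linear map of rank $k\ge1$ defined on $\mathcal Z$. Suppose $\mathcal P$ is a polytope with $v$ vertices, and
$$p(\mathcal Z\cap\varepsilon Q)\subset\mathcal P\subset p(\mathcal Z\cap CQ).$$
Then
$$\log v\ge\frac{\varepsilon^2k^2}{18\,C^2m}.$$
\end{lem}

\begin{proof}
Let $E$ be the orthogonal complement of $\ker p$ in $\mathcal Z$. Identify $p(\mathcal Z)$ with $E$, so that $p$ becomes orthogonal projection. Then $\mathcal P$ contains $E\cap\varepsilon Q$, and lies in the ball of radius $C\sqrt m$. Let $g$ be a standard Gaussian vector in $E$, and set
$$w=\mathbb E\max_{y\in\mathcal P}\langle g,y\rangle.$$
The maximum is attained at a vertex. The usual bound for the maximum of $v$ Gaussian variables gives $w\le C\sqrt m\sqrt{2\log v}$.

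By Vaaler's theorem \cite{Va}, the $k$--dimensional volume of $E\cap\varepsilon Q$ is at least $(2\varepsilon)^k$. By Urysohn's inequality \cite[Chapter 1]{Pi}, $w$ is at least the corresponding quantity for a ball of this volume. The unit ball in $\R^k$ has volume at most $(2\pi e/k)^{k/2}$, and $\mathbb E|g|\ge\sqrt{k/2}$. Therefore
$$w\ge2\varepsilon\sqrt{\frac k{2\pi e}}\sqrt{\frac k2}\ge\frac{\varepsilon k}3.$$
Comparing the two bounds proves the lemma.
\end{proof}

Here is the key estimate.

\begin{prop}\label{vertices}
Suppose $R\subset X$ is calibrated. There is $c>0$ with the following property. Let $\wt X\to X$ be an $n$--fold cover, possibly disconnected, and let $p$ be a linear map of rank at least $n$ defined on $H_1(\wt M;\R)$. Then the polytope $p\big(f_*\mathcal F(\wt N)\big)$ has at least $e^{cn}$ vertices.
\end{prop}

\begin{proof}
Triangulate $M$ and $N$ so that $f$ is simplicial, and lift the triangulations. Let $m$ be the number of edges of $M$. Let $\mathcal Z\subset\R^{mn}$ be the space of real simplicial 1--cycles of $\wt M$. The constants in this proof do not depend on the cover.

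\step1{The face is not too large}

An integral simplicial 1--cocycle $\phi$ on $\wt N$ is dual to a normal surface which meets each edge $e$ in $|\phi(e)|$ points. The edges have bounded valence, so this surface has at most $C_1\|\phi\|_1$ normal arcs. Hence the class dual to $\phi$ has Thurston norm at most $C_1\|\phi\|_1$. The same then holds for real cocycles.

By the Hahn--Banach theorem, every element of $B(\wt N)$ is represented by a simplicial cycle whose coefficients have absolute value at most $C_1$. After folding,
\begin{equation}\label{outer}
f_*\mathcal F(\wt N)\subset\{[z]\mid z\in\mathcal Z,\ \|z\|_\infty\le2C_1\}.
\end{equation}

\step2{The face contains a section of a cube}

Push the 1--skeleton of $M$ into $\mathrm{int}(M)$. For each vertex $u$ choose a 3--form $\mu_u$ of integral one supported near $u$. For each edge $e$ from $u$ to $u'$, choose a 2--form $\theta_e$ with $d\theta_e=\mu_{u'}-\mu_u$, supported in a contractible neighborhood of $e$ in $\mathrm{int}(M)$. These forms lift to forms indexed by the vertices and edges of $\wt M$. For $z\in\mathcal Z$, the form $\theta_z=\sum z_e\theta_e$ is closed. Up to a sign fixed by convention, it is Poincar\'e dual to $z$.

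The union of the supports of the $\theta_e$ in $M$ is compact and disjoint from $R_+\cup R_-$. So the strict inequality in (C1) holds uniformly there. Since this is a pointwise condition, there is $\varepsilon>0$, independent of the cover, such that
$$|(\omega+2\pi\theta_z)(P)|\le-K(P)$$
for all tangent planes $P$ of $\wt N$, whenever $\|z\|_\infty\le\varepsilon$. The form $\theta_z$ vanishes on $\wt R_\pm$. Let $e_0$ be the Poincar\'e dual of $\omega/2\pi$ in $\wt N$. By Lemma \ref{GB} and (C2),
\begin{equation}\label{inner}
e_0+[z]\in\mathcal F(\wt N)\qquad\text{for all }z\in\mathcal Z\text{ with }\|z\|_\infty\le\varepsilon.
\end{equation}

\step3{Count the vertices}

Regard $p$ as a map on $\mathcal Z$, and let $\mathcal P=p\big(f_*\mathcal F(\wt N)\big)-p(f_*e_0)$. By (\ref{outer}) and (\ref{inner}), Lemma \ref{convex} applies in $\R^{mn}$ with $C=4C_1$ and $k\ge n$. We can take $c=\varepsilon^2/(288\,C_1^2m)$.
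\end{proof}

\section{Finding a calibrated surface}

Our goal in this section is

\begin{thm}\label{exist}
Every hyperbolic 3--manifold of finite volume has a finite cover which contains a calibrated surface.
\end{thm}

We will embed a quasi-Fuchsian surface with a very wide collar. Its area form, pulled back to the collar, is very small near the two ends of the collar. The difficulty is to extend it to a closed form which stays small on the rest of the manifold.

Write the manifold as $X=\mathbb H^3/\Gamma$. In this section $X$ is complete, and may have cusps. We use two deep results. First, $\Gamma$ contains a quasi-Fuchsian subgroup $H$ without parabolics, which is the group of a closed orientable surface. This is due to Kahn and Markovic \cite{KaM} when $X$ is closed, and to Masters and Zhang \cite{MZ} and Baker and Cooper \cite{BC} when $X$ has cusps. Second, every geometrically finite subgroup of $\Gamma$ is a retract of a subgroup of finite index. This follows from the work of Agol \cite{Ag} and Wise \cite{Wi}; see \cite{CDW,AFW}.

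Choose a small disk in the domain of discontinuity of $H$ which is disjoint from its $H$--translates. The pairs of fixed points of loxodromic elements of $\Gamma$ are dense in $S^2\times S^2$. So $\Gamma$ contains a Schottky group $F_2$ of rank two whose four defining disks lie in the chosen disk. By the Klein combination theorem, $H$ and $F_2$ generate a geometrically finite free product $H*F_2$.

After passing to a finite cover, we may assume that $\Gamma$ retracts onto $H*F_2$. Then $H$ is a retract of $\Gamma$, hence is separable. We also get a surjection
$$\psi\colon\Gamma\to F_2,\qquad\psi(H)=1.$$
We fix this $\Gamma$ from now on.

The next lemma uses $\psi$ to produce small primitives. The relation between bounded primitives and non-amenability is due to Block and Weinberger \cite{BW}.

\begin{lem}\label{primitive}
There is a constant $C_0$ with the following property. Suppose $H\subset\Gamma'\subset\Gamma$, where $\Gamma'$ has finite index, and suppose $b>0$. Then there is a subgroup $\Gamma''$ of finite index, with $H\subset\Gamma''\subset\Gamma'$, such that every compactly supported 3--form $\nu$ on $X''=\mathbb H^3/\Gamma''$ with $\int\nu=0$ has a compactly supported primitive $\theta$ satisfying
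$$\|\theta\|_\infty\le C_0\Big(\|\nu\|_\infty+\frac{\|\nu\|_1}b\Big).$$
\end{lem}

\begin{proof}
Choose disjoint cusp neighborhoods in $X$, with metric $ds^2+e^{-2s}g_T$ for $s\ge0$. Let $X_c$ be the compact manifold obtained by deleting the parts where $s>1$. Cover $X_c$ by finitely many small convex balls $B_u$, each meeting $X_c$, with radii much less than the injectivity radius on $X_c$. Let $\G$ be the graph with a vertex for each ball and an edge for each intersecting pair. Then $\pi_1(\G)$ surjects onto $\Gamma$, so each connected cover of $X$ determines a connected cover of $\G$. For a set $\Omega$ of vertices, let $\partial\Omega$ be the set of edges with exactly one end in $\Omega$.

\step1{An isoperimetric inequality}

The cover of $\G$ corresponding to $\ker\psi$ has a free cocompact action of $F_2$. So there is $h_0>0$ such that
\begin{equation}\label{iso}
|\partial\Omega|\ge h_0|\Omega|
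\end{equation}
for all finite sets $\Omega$ in this graph. The same inequality, with the same $h_0$, holds in any cover of this graph. Indeed, push the characteristic function of $\Omega$ forward, and apply (\ref{iso}) to the superlevel sets of the resulting function. In particular (\ref{iso}) holds in the graph $\G'_\infty$ corresponding to $\Gamma'\cap\ker\psi$.

By Selberg's theorem, $F_2$ has a decreasing sequence of normal subgroups $N_k$ of finite index, with trivial intersection, whose quotients form an expander family. This property passes to subgroups of finite index; see \cite{Lub}. Let $\Gamma_k=\Gamma'\cap\psi^{-1}(N_k)$, and let $\G_k$ be the corresponding graph. Then $H\subset\Gamma_k$, and the $\G_k$ are expanders with some constant $h'>0$, which may depend on $\Gamma'$.

Suppose $\Omega$ contains at most half the vertices of $\G_k$, and $|\partial\Omega|\le b$. Then $|\Omega|\le b/h'$. If $k$ is large, all balls of radius $b/h'+2$ in $\G_k$ lift isomorphically to $\G'_\infty$. So each component of $\Omega$ lifts together with its boundary edges, and $\Omega$ satisfies (\ref{iso}).

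Fix such a $k$, and put $\Gamma''=\Gamma_k$ and $\G''=\G_k$. We have shown that
\begin{equation}\label{iso2}
|\partial\Omega|\ge\min(h_0|\Omega|,\,b)
\end{equation}
whenever $\Omega$ contains at most half the vertices of $\G''$. In the rest of the proof, $O(\cdot)$ denotes a bound whose constant depends only on $X$.

\step2{Move the form out of the cusps}

In a cusp of $X''$, write $\nu=\rho\,e^{-2s}ds\wedge dA$, where $dA$ is the flat area form. Set
$$\theta_c=-\Big(\int_s^\infty\rho\,e^{-2t}\,dt\Big)dA.$$
Then $d\theta_c=\nu$ and $\|\theta_c\|_\infty\le\frac12\|\nu\|_\infty$, and $\theta_c$ vanishes for large $s$. Let $\beta(s)$ be a fixed monotone function which is $0$ near $s=0$ and is $1$ for $s\ge1$. The form $\nu'=\nu-d(\beta\theta_c)$ is supported over $X_c$, and it satisfies
$$\int\nu'=0,\qquad\|\nu'\|_\infty=O(\|\nu\|_\infty),\qquad\|\nu'\|_1\le2\|\nu\|_1.$$

\step3{Reduce to a flow on the graph}

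Fix a partition of unity $\{\varphi_u\}$ on $X_c$ subordinate to the balls. Fix 3--forms $\mu_u$ of integral one supported in $B_u$. For an edge $e$ from $u$ to $u'$, fix a 2--form $\theta_e$ supported in $B_u\cup B_{u'}$ with $d\theta_e=\mu_{u'}-\mu_u$. Lift all these to $X''$.

Put $a_u=\int\varphi_u\nu'$. By the Poincar\'e lemma with compact supports,
$$\varphi_u\nu'-a_u\mu_u=d\theta_u,$$
where $\theta_u$ is supported in $B_u$ and $\|\theta_u\|_\infty=O(\|\nu\|_\infty)$. We also have
$$\sum a_u=0,\qquad|a_u|=O(\|\nu\|_\infty),\qquad\sum|a_u|\le2\|\nu\|_1.$$
By (\ref{iso2}), there is $\delta=O(\|\nu\|_\infty+\|\nu\|_1/b)$ such that
$$\Big|\sum_{u\in\Omega}a_u\Big|\le\delta\,|\partial\Omega|$$
whenever $\Omega$ contains at most half the vertices. Neither side changes when $\Omega$ is replaced by its complement, so this holds for all $\Omega$. By the max-flow min-cut theorem, there is a real 1--chain $y$ on $\G''$ with boundary $\sum a_uu$ and with $\|y\|_\infty\le\delta$. The form
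$$\theta=\beta\theta_c+\sum_u\theta_u+\sum_ey_e\theta_e$$
is a primitive of $\nu$. The supports of the terms have bounded overlap, so $\theta$ satisfies the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
The manifold $X_H=\mathbb H^3/H$ is diffeomorphic to $R\times\R$, where $R$ is a closed oriented surface. Let $g_\pm$ be the hyperbolic metrics on the two components of its conformal boundary. Let $\omega_\pm$ be their area forms, with the orientation of $R$. Both have integral $2\pi|\chi(R)|$.

\step1{Compare the ends with Fuchsian ends}

Each end of $X_H$ is foliated by the Epstein surfaces of $g_\pm$. In the corresponding coordinates its metric is
$$dr^2+\tfrac14e^{2r}g_\pm+g'_\pm+e^{-2r}g''_\pm\qquad(r\text{ large}),$$
for fixed symmetric tensors $g'_\pm,g''_\pm$ on $R$; see \cite[Section 5]{KS}. The Fuchsian metric $dr^2+\cosh^2(r)\,g_\pm$ has the same leading term. So the difference between the two metrics, measured in either of them, is $O(e^{-2r})$ in the $C^2$ norm.

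Fix a large number $r_1$, and interpolate with a cutoff function on $[r_1,r_1+1]$. We obtain a metric on $R\times[0,\infty)$ for each end, which is Fuchsian for $r\le r_1$ and is the metric of $X_H$ for $r\ge r_1+1$. If $r_1$ is large enough, this metric has curvature at most $-\frac12$, and
\begin{equation}\label{decay}
|\omega_\pm|\le5e^{-2r}<\tfrac14\qquad\text{for }r\ge r_1.
\end{equation}

For $L\ge r_1$, let $A_L\subset X_H$ be the compact submanifold obtained by deleting the part $r>L$ of both ends. Since $\omega_+$ and $\omega_-$ have the same integral, there is a closed 2--form $\omega_*$ on $X_H$ which equals $\omega_\pm$ on the part $r\ge r_1$ of the respective end.

\step2{Extend the form over a finite cover}

Let $\varepsilon>0$ be small, and let $L>r_1+3$ be large. Choose a function $\lambda$ on $X_H$ which is $1$ on $A_{L-1}$ and $0$ outside $A_L$, and which in between is a monotone function of $r$ with $|\lambda'|\le2$. Let $\nu=d(\lambda\omega_*)$. Then
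$$\int\nu=0,\qquad\|\nu\|_\infty=O(e^{-2L}),\qquad\|\nu\|_1=4\pi|\chi(R)|.$$

Since $H$ is separable, there is a subgroup $\Gamma'\supset H$ of finite index such that $A_{L+1}$ embeds in $\mathbb H^3/\Gamma'$; see \cite{Sc}. It then embeds in the cover $X''$ given by Lemma \ref{primitive}, and we regard $\lambda\omega_*$ and $\nu$ as forms on $X''$. The constant $C_0$ does not depend on $\Gamma'$. So if $L$ and $b$ are large enough, $\nu$ has a compactly supported primitive $\theta$ on $X''$ with $\|\theta\|_\infty\le\varepsilon$.

The form $\lambda\omega_*-\theta$ is closed. We now correct it near $R$. On $A_{r_1+2}$ the form $\theta$ is closed. This is a fixed compact manifold, independent of $\varepsilon$ and $L$, and its second cohomology is spanned by $\omega_*$. So on $A_{r_1+2}$ we can write
$$\theta=a\omega_*+d\alpha,\qquad|a|+\|\alpha\|_\infty=O(\varepsilon).$$
(The \v Cech--de Rham construction of $\alpha$ only uses the homotopy operators of the Poincar\'e lemma, which are bounded in the supremum norm.) Fix a cutoff function $\beta$ which is $1$ on $A_{r_1+1}$ and is supported in the interior of $A_{r_1+2}$. Set
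$$\omega'=\frac1{1-a}\big(\lambda\omega_*-\theta+d(\beta\alpha)\big).$$
This is a compactly supported closed form on $X''$, and it equals $\omega_*$ on $A_{r_1+1}$. By (\ref{decay}), its norm outside $A_{r_1+1}$ is at most $\frac14+O(\varepsilon)$. We choose $\varepsilon$ so that this is less than $\frac12$.

\step3{Check the conditions}

Regard $R$ as a cross-section of $A_{r_1}\subset X''$. It is incompressible. The manifold $M$ obtained by cutting along $R$ can be written as
$$M=\big(X''-\mathrm{int}(A_{r_1})\big)\cup\big(R_+\times[0,r_1]\big)\cup\big(R_-\times[0,r_1]\big).$$
Give $M$ the metrics of Step 1 where $r\le r_1+1$, and the hyperbolic metric elsewhere. Let $\omega$ be $\omega_\pm$ on the two collars, and $\omega'$ elsewhere. The metric and the form both extend smoothly to the double $N$ by reflection.

Condition (C2) holds because $\omega$ restricts to the hyperbolic area forms on $R_\pm$. On the collars the curvature is $-1$ and the norm of $\omega$ is $\cosh^{-2}(r)$, which is less than $1$ when $r>0$. Elsewhere the curvature is at most $-\frac12$ and the norm of $\omega$ is less than $\frac12$. This gives (C1).
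\end{proof}

\section{The lower bounds}

The following proposition covers both the closed case and the case with boundary.

\begin{prop}\label{lower}
Suppose $R\subset X$ is calibrated. There is $c>0$ with the following property. Suppose an $n$--fold cover $\wt X$ of $X$, possibly disconnected, is embedded with incompressible boundary in a closed connected irreducible manifold $Z$. Let $S\subset Z-\wt X$ be either empty, or a connected norm-minimizing surface of genus at least two. Then no component of $\wt R$ separates $Z$, and
$$\dim HM(Z|\wt R\cup S)\ge e^{cn}.$$
\end{prop}

\begin{proof}
Let $W$ be $Z$ cut along $\wt R$. It contains $\wt M$, and $\omega$ extends by zero to a closed form on $W$. Suppose a component $F$ of $\wt R$ separates $Z$. Apply Stokes' theorem to the part of $W$ on one side of $F$. By (C2), the two copies of each other component of $\wt R$ on this side give cancelling contributions. So $\chi(F)=0$, a contradiction.

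The surface $\wt R$ is incompressible in $Z$, so $DW$ is irreducible. It is the union, along incompressible tori, of $\wt N$ and $N'=V\sqcup-V$, where $V=Z-\mathrm{int}(\wt X)$. By (\ref{sum}),
$$B(DW)=i_*B(\wt N)+j_*B(N').$$
By the additivity of the Thurston norm, $S$ is norm-minimizing in $V$. Let $\mathcal F'$ be the face of $B(N')$ on which $S$ and its mirror copy $S'$ both evaluate to $|\chi(S)|$. If $S$ is empty, let $\mathcal F'=B(N')$.

The surfaces $\wt R_\pm$ are disjoint from $N'$, and $S\cup S'$ is disjoint from $\wt N$. So the face of $B(DW)$ on which the class of $\Sigma=\wt R_+\cup\wt R_-\cup S\cup S'$ is maximal is
$$\mathcal E=i_*\mathcal F(\wt N)+j_*\mathcal F'.$$
Each point of $\mathcal E$ evaluates to $|\chi(F)|$ on each component $F$ of $\Sigma$. Apply (HM2) to the components of $DW$. It shows that $\dim HM(DW|\Sigma)$ is at least the number of vertices of $\mathcal E$.

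A Minkowski sum of polytopes has at least as many vertices as each summand. A polytope has at least as many vertices as any linear image of it. Folding $DW$ onto $W$, we see that $\mathcal E$ has at least as many vertices as $p\big(f_*\mathcal F(\wt N)\big)$, where
$$p\colon H_1(\wt M;\R)\to H_1(W;\R)$$
is induced by inclusion.

Now $\partial W=\wt R_+\sqcup\wt R_-$ lies in $\wt M$. By Poincar\'e duality, the image of $H_1(\partial W;\R)$ in $H_1(W;\R)$ has half the dimension of $H_1(\partial W;\R)$. Therefore
$$\mathrm{rank}\,p\ge b_1(\wt R)\ge|\chi(\wt R)|\ge n.$$
Proposition \ref{vertices} gives $\dim HM(DW|\Sigma)\ge e^{c'n}$, where $c'>0$ depends only on $(X,R)$. By Proposition \ref{double}, we can take $c=c'/2$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Let $X$ be a hyperbolic piece of $Y$, or $Y$ itself if $Y$ is hyperbolic. By Theorem \ref{exist}, some finite cover $X''$ of $X$ contains a calibrated surface.

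The profinite topology of $\pi_1(Y)$ induces the full profinite topology on $\pi_1(X)$, by Wilton and Zalesskii \cite[Theorem A]{WZ}. So there is a finite cover $Y_0\to Y$ such that some component $X_0$ of the preimage of $X$ covers $X''$. Then $X_0$ contains a calibrated surface $R$.

Given an $n$--fold cover $\wt Y\to Y_0$, let $\wt X$ be the preimage of $X_0$. Apply Proposition \ref{lower} with $Z=\wt Y$ and $S=\emptyset$, and then Proposition \ref{double}. We get
$$\dim\HF(\wt Y)\ge\dim HM(\wt Y|\wt R)\ge e^{cn}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
Choose $Y_0$, $X_0$ and $R$ as in the previous proof. The theorem of Wilton and Zalesskii is applied here to the double of $Y$, and the resulting cover is restricted to $Y$. We may assume that $X_0$ lies in the interior of $Y_0$.

For a connected $n$--fold cover $\wt Y\to Y_0$, the sutured manifold $(\wt Y,\wt\gamma)$ is balanced and taut. Let $(Z,S)$ be a closure of it in the sense of \cite[Section 4]{KM2}. That is, attach a product $T\times[-1,1]$ along the sutures, where $T$ is a connected surface of large genus, and identify the two resulting boundary components to a single surface $S$.

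The manifold $\wt Y\cup(T\times[-1,1])$ is taut. So $Z$ is irreducible, and $S$ is incompressible and norm-minimizing. The gluings are along incompressible annuli and along $S$, so $\wt Y$ is $\pi_1$--injective in $Z$. Hence the preimage $\wt X$ of $X_0$ has incompressible boundary in $Z$. It is disjoint from $S$.

Lekili \cite{Lek} identified $SFH(\wt Y,\wt\gamma)$ with the top term of $HF^+(Z;\Z/2)$ along $S$. By (HM1) and Proposition \ref{lower},
$$\dim SFH(\wt Y,\wt\gamma)\ge\dim HM(Z|S)\ge\dim HM(Z|\wt R\cup S)\ge e^{cn}.\qedhere$$
\end{proof}

\section{The upper bounds}

The upper bounds come from counting generators. The only issue is admissibility, which we arrange in a way that survives in covers.

\begin{lem}\label{upper}
Suppose a closed connected 3--manifold $Y$ has a triangulation with $t$ tetrahedra, and let $g=t+1$. Then every connected $n$--fold cover $\wt Y$ of $Y$ satisfies
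$$\dim\HF(\wt Y)\le(16g+3)^{gn}.$$
\end{lem}

\begin{proof}
The triangulation gives a Heegaard diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,z)$ of genus $g$. Its $\alpha$ curves correspond to the triangles outside a maximal tree of the dual graph, and its $\beta$ curves correspond to the edges outside a maximal tree of the 1--skeleton. Each $\alpha_i$ meets the $\beta$ curves at most three times. So the $\beta$ curves meet the connected surface $\Sigma-\boldsymbol\alpha$ in at most $4g$ arcs and circles, which we call strands.

Join $z$ to each of the two sides of each $\alpha_i$ by an arc in $\Sigma-\boldsymbol\alpha$. By following a spanning tree of the adjacency graph of the regions, we can choose these $2g$ arcs to be disjoint away from $z$, and so that each crosses every strand at most once. Along each arc, push all the strands that it crosses over its endpoint, by a finger move. Now each $\alpha_i$ has at most $16g+3$ intersection points. Moreover, the region containing $z$ touches each $\alpha_i$ from both sides.

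The preimage of this diagram is an $n$--pointed diagram for $\wt Y$, with $gn$ curves of each kind. Each lifted $\alpha$ curve is touched on both sides by regions containing basepoints. Consider a periodic domain with multiplicity zero at all the basepoints. If an $\alpha$ curve has coefficient $a\ne0$ in its boundary, then both $a$ and $-a$ occur as local multiplicities. If no $\alpha$ curve occurs, the domain is a combination of the components of the complement of the $\beta$ curves. Each of these contains a basepoint, so the domain is zero.

Hence the lifted diagram is weakly admissible. It has at most $(16g+3)^{gn}$ generators, and its homology has dimension $2^{n-1}\dim\HF(\wt Y)$; see \cite[Section 4]{OSz2}.
\end{proof}

This completes the proof of Theorem \ref{main}, and shows that $h(Y)$ is always finite. For graph manifolds we use covers which unwrap the fibres. The construction is Hempel's \cite{He}; it was used by Francaviglia, Frigerio and Martelli \cite{FFM} to show that graph manifolds have vanishing stable complexity.

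\begin{proof}[Proof of Theorem \ref{detect}]
By geometrization, the simplicial volume of $Y$ is positive exactly when $Y$ has a hyperbolic piece, and otherwise $Y$ is a graph manifold. In the first case $h(Y)>0$ by Theorem \ref{main}.

Suppose $Y$ is a graph manifold, and let $Y_0$ be any finite cover. It has a further finite cover $Y_1$ which is a torus bundle over the circle, a circle bundle over a surface of positive genus, or a union of products $S^1\times\Sigma_v$ along incompressible tori; see \cite{AFW}. After cutting along further tori, we may assume in all cases that $Y_1$ is a union of products $S^1\times\Sigma_v$, where each $\Sigma_v$ has at least two boundary components. Let $b_v=b_1(S^1\times\Sigma_v)$ and $b=\max b_v$. Below, the implied constants depend only on $Y_1$.

Fix $m\ge2$. The cover of $S^1\times\Sigma_v$ with deck group $H_1(S^1\times\Sigma_v;\Z/m)$ has degree $m^{b_v}$. It is a product $S^1\times\Sigma'_v$, where $\Sigma'_v\to\Sigma_v$ has degree $m^{b_v-1}$. Each boundary circle of $\Sigma_v$ is primitive in homology. So each boundary torus of the cover corresponds to the subgroup $m\Z^2\subset\Z^2$.

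Take $m^{b-b_v}$ copies of the cover of each piece. They can be glued to a cover of $Y_1$ of degree $m^b$. Let $Y_m$ be a component of it, of degree $d\le m^b$.

Triangulate $\Sigma'_v$ with one vertex on each boundary circle and no other vertices. This takes $O(m^{b_v-1})$ triangles, and gives a triangulation of $S^1\times\Sigma'_v$ with $O(m^{b_v-1})$ tetrahedra. In the bases given by the fibres and the boundary circles, the gluing matrices of $Y_m$ are the same as those of $Y_1$. So each gluing can be realized with a bounded number of extra tetrahedra. Thus $Y_m$ has a triangulation with $O(d/m)$ tetrahedra.

Apply Lemma \ref{upper} to $Y_m$ itself, with $n=1$. Since $d\le m^b$, we get
$$\frac{\log\dim\HF(Y_m)}d=O\Big(\frac{\log m}m\Big).$$
This tends to zero as $m\to\infty$. Since $Y_0$ was arbitrary, $h(Y)=0$.
\end{proof}

\end{document}
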